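# On the recognition of the smooth four-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether a closed triangulated 4-manifold is PL homeomorphic, or equivalently diffeomorphic, to the standard sphere $S^4$. It follows that no closed smooth 4-manifold can be recognized up to diffeomorphism, and that combinatorial 5-manifolds cannot be recognized among simplicial complexes. The proof constructs a smooth 2-knot in the standard $S^4$ whose group has an unsolvable word problem. This knot is assembled from twist-spun knots by surgeries along circles. One of the surgeries imposes a conjugacy between two involutions, and this single relation forces arbitrarily many others.

## 1 Introduction

### 1.1 General introduction

A closed smooth 4-manifold $X$ is *recognizable* if some algorithm decides whether a given closed triangulated 4-manifold is diffeomorphic to $X$. The PL and smooth classifications agree in this dimension.

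Rubinstein and Thompson showed that the 3-sphere can be recognized [Ru, Th]. S. P. Novikov showed that spheres of dimension at least five cannot [VKF]. In dimension four, Markov found a manifold that is unrecognizable up to homeomorphism [Ma], and Boone, Haken and Poénaru treated the smooth case [BHP]. Markov's example is a connected sum of copies of $S^2\times S^2$. The number of copies was reduced in a series of works, including [CL, Go2, Ta, KLR].

Macmanus and Vankov recently proved that triviality is undecidable for balanced group presentations [MV]. With Freedman's theorem, they deduced that $S^4$ is unrecognizable up to *homeomorphism*. Their homotopy spheres are not known to be standard. In the smooth category they obtain the unrecognizability of $S^2\times S^2$, and they state that the case of $S^4$ remains open [MV, §1.2].

In this article, we settle that case. We use neither Freedman's theorem nor the results of [MV].

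### 1.2 Conventions and notations

We set $g^h=h^{-1}gh$ and $[g,h]=g^{-1}g^h$. We say that $h$ *inverts* $g$ if $g^h=g^{-1}$.

We use normal forms in amalgamated products [LS] and the following consequence. If $H_1\le\Gamma_1$ and $H_2\le\Gamma_2$ meet $C$ in the same subgroup $C_0$, then they generate $H_1*_{C_0}H_2$ in $\Gamma_1*_C\Gamma_2$, and this subgroup meets $\Gamma_i$ in $H_i$.

Let $M\le\Gamma$ act on a finite cyclic group $\langle g\rangle$ through a character $M\to\{\pm1\}$. We say that $\Gamma*_M(\langle g\rangle\rtimes M)$ is obtained by *adjoining $g$ along $M$*. It has two standard properties.

**(A1)** It is the semidirect product with $\Gamma$ of the free product of the groups $\langle g\rangle^\gamma$, indexed by the cosets $M\gamma$.

**(A2)** For $H\le\Gamma$, the subgroup $\langle H,g\rangle$ is obtained from $H$ by adjoining $g$ along $H\cap M$.

Set $\Phi=\langle\sigma,\mu\mid\sigma^2\rangle$. The *parity* of an element of $\Phi$ is that of its number of letters $\sigma$. Let $\Psi$ be the normal closure of $(\sigma\mu)^2$. The quotient $\Phi/\Psi$ is infinite dihedral, and $\Psi$ is generated by the $(\sigma\mu^i)^2$, for $i\in\mathbb Z$.

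For elements $\tau,m$ of a group, with $\tau^2=1$, let $\varphi[\tau,m]$ be the homomorphism on $\Phi$ that maps $\sigma$ to $\tau$ and $\mu$ to $m$. If $E$ commutes with $m$ and $\tau$ inverts $E$, then $(\tau m^iE^i)^2=(\tau m^i)^2$, so that
$$\varphi[\tau,mE]=\varphi[\tau,m]\quad\text{on }\Psi.\tag{1}$$

### 1.3 Expanded introduction

Fix a finitely presented group with an unsolvable word problem, generated by involutions $u_1,\dots,u_{l-1}$. To get one, start with a Novikov–Boone group and amalgamate a dihedral group along the cyclic subgroup of each generator. An *input* is a word $\omega$ in $u_1,\dots,u_{l-1}$. It is *trivial* if it represents $1$ in this group.

The following three statements are proved in Subsection 5.2.

**Theorem 1.1.** *There is an algorithm that associates a closed triangulated 4-manifold $X_\omega$ with each input $\omega$, such that*

- *if $\omega$ is trivial, then $X_\omega$ is diffeomorphic to the standard $S^4$;*
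- *otherwise, $X_\omega$ is not simply connected.*

*In particular, $S^4$ is not recognizable.*

**Corollary 1.2.**

1. *No closed connected smooth 4-manifold is recognizable.*
2. *No algorithm decides whether a finite 5-dimensional simplicial complex is a combinatorial manifold.*
3. *The number of bistellar moves needed to turn a PL triangulation of $S^4$ into the boundary of the 5-simplex has no computable bound in terms of its number of simplices.*

Lower bounds given by towers of exponentials were obtained for the last question by Lishak and Nabutovsky [LN].

**Theorem 1.3.** *There is a smooth 2-knot in the standard $S^4$ whose group has an unsolvable word problem.*

González-Acuña, Gordon and Simon studied such unsolvability questions for knots of higher dimension, and left the case of 2-knots open [GGS].

Let us describe the method. Homotopic circles in a 4-manifold are isotopic. We therefore look for a manifold $Y$ that gives $S^4$ by surgery along one circle, and whose group has an unsolvable word problem. Section 2 produces such surgery descriptions of $S^4$, but it allows only one relation for each new generator or knot.

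Section 3 overcomes this restriction with a relation $t^z=tb$, where $t$ is an involution. The letters of the word $z$ commute with different powers of $b$, so they can be removed one at a time. Each removal yields a new relation. Section 4 uses these relations to show that a test element vanishes when $\omega$ is trivial. Section 5 shows that it survives otherwise.

Several ingredients have precedents. We use Mihailova's subgroups [Mi] and a last step in the manner of Rabin [Ra]. Kanenobu [Ka] and Joseph and Pongtanapaisan [JP] used coprime periods to separate the summands of a sum of twist-spun knots. The extraction of many relations from a few by means of symmetries is central in [MV] and in the work of Ren described there.

## 2 Twist-spun knots

### 2.1 Their groups

The group of the $r$-twist spin of a classical knot is obtained from the group of that knot by making the $r$-th power of a meridian central [Ze].

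For odd $r\ge1$, the 2-twist spin of the $(2,r)$ torus knot has the *metacyclic* group
$$\langle\xi,g\mid g^r=1,\ g^\xi=g^{-1}\rangle,$$
with meridian $\xi$.

The $r$-twist spin of the trefoil has the group
$$T_r=\langle\xi,\eta\mid\xi\eta\xi=\eta\xi\eta,\ \xi^r=\eta^r\rangle,$$
again with meridian $\xi$. Its commutator subgroup $A_r$ consists of the words of total exponent zero. The group $A_3$ is the quaternion group of order 8 [Ze].

Set $\Delta=\xi\eta\xi$. Conjugation by $\Delta$ exchanges $\xi$ and $\eta$, and $\Delta^2$ is central. Define two elements of $A_r$ by
$$\delta=\Delta\xi^{-3},\qquad \ell=\Delta^2\xi^{-6}.$$
In the trefoil group $T_0$, the subgroup $\langle\xi,\ell\rangle\cong\mathbb Z^2$ is the peripheral subgroup.

Let $\iota$ be the automorphism of $T_r$ that inverts $\xi$ and $\eta$. Direct computation gives
$$\delta\xi\delta^{-1}=\eta,\qquad\iota(\delta)^{-1}\delta=\ell,\qquad\iota(\ell)=\ell^{-1},\qquad[\ell,\xi]=1.$$

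**Lemma 2.1.** *Let $r\in\{5,13\}$. Then $\ell\neq1$. Furthermore, there is an $\alpha\in A_r$ such that, for $Q=\iota(\alpha)^{-1}\alpha$, the commutators $[Q,\xi^i]$, $i\in\mathbb Z$, generate $A_r$.*

**Proof:** Map $\xi$ and $\eta$ to $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\-1&1\end{smallmatrix}\right)$ in $PSL_2(\mathbb Z/r)$. Then $\ell$ has the same image as $\xi^{-6}$, and this image is nontrivial.

Since $r\equiv1\pmod 4$, the element $\kappa=\Delta^{(r-1)/2}\xi^{-2r}$ is central. Set $\alpha=\eta^{(r+1)/2}\xi\kappa$, which has total exponent zero. Then $Q=\kappa^2\xi\eta^{r+1}\xi$ is $\Delta$ times a central element, so $[Q,\xi^i]=\eta^{-i}\xi^i$.

The subgroup generated by these elements contains $\eta^{-1}\xi$. It is normalized by $\xi$, because
$$(\eta^{-i}\xi^i)^{\xi^j}=(\eta^{-j}\xi^j)^{-1}(\eta^{-i-j}\xi^{i+j}).$$
It is thus normal with a cyclic quotient, and it equals $A_r$. ⋄

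**Lemma 2.2.** *Let $\tau$ be an element of a group $\Gamma$ with $\tau^2=1$.*

1. *Let $g$ have odd order and let $E$ invert $g$. If $\tau$ and $\tau^g$ both invert $E$, then $\tau$ commutes with $g$.*
2. *Let $T_r$ be mapped to $\Gamma$, and let $i\equiv1\pmod r$. If $\tau$ and $\tau^\delta$ both invert $\xi^i$, then $\tau$ acts on the image of $A_r$ as $\iota$, and $\tau^\delta=\tau\ell$.*

**Proof:** In the first case, $\tau$ inverts $gEg^{-1}=g^2E$, whose inverse is $g^2E^{-1}$. Hence $(g^2)^\tau=g^2$.

In the second case, $\tau$ inverts $\xi^i$ and $\delta\xi^i\delta^{-1}=\eta^i$. These two elements are obtained from $\xi$ and $\eta$ by multiplying by the same central element of $T_r$. Substituting them for $\xi$ and $\eta$ therefore leaves every word of total exponent zero unchanged. So $\tau$ acts as $\iota$ on $A_r$, and $\tau^\delta=\tau\,\iota(\delta)^{-1}\delta$. ⋄

### 2.2 Triangular surgeries

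A *block* is either $S^1\times S^3$, or the manifold $(S^4\setminus(S^2\times \mathring D^2))\cup(D^3\times S^1)$ obtained by surgery on a twist-spun knot. Its *core* is the circle $S^1\times\{*\}$ or $\{0\}\times S^1$. In the second case, the group of the block is the knot group, and the core represents the meridian.

Surgery on the core gives $S^4$ for both framings. This is clear for $S^1\times S^3$. For a knot, one framing restores $S^4$ and the other gives the Gluck twist. The Gluck twist of a twist-spun knot is diffeomorphic to $S^4$, by Gordon [Go1] and, for spun knots, by Gluck [Gl].

**Proposition 2.3.** *Let $Y_0,\dots,Y_\nu$ be blocks, and let $R_0,\dots,R_\nu$ be disjoint circles in their connected sum. Assume that $R_i$ represents the core of $Y_i$, or its inverse, modulo the normal closure of the $\pi_1(Y_j)$ with $j<i$. Then surgery on these circles, with arbitrary framings, gives the standard $S^4$.*

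**Proof:** The circle $R_0$ is homotopic, hence ambient isotopic, to the core of $Y_0$. Surgery on it gives $S^4\#Y_1\#\cdots\#Y_\nu$. The other circles now represent their images in $\pi_1(Y_1)*\cdots*\pi_1(Y_\nu)$, and we conclude by induction. ⋄

## 3 The manifold $Y$

### 3.1 A membership problem

Let $W$ be the free product of $l$ groups of order two, with generators $u_1,\dots,u_l$. Let $\mathcal R$ be the finite set of relators of the group fixed in Subsection 1.3, and let $R$ be its normal closure in $W$. The extra generator $u_l$ spans a free factor of $W/R$. So $[\omega,u_l]\notin R$ when $\omega$ is nontrivial.

Set $k=1+l+l|\mathcal R|$. Choose distinct primes $p,q,p_1,\dots,p_k$ larger than $l$ and $13$, and set
$$P_s=p_1\cdots p_s,\qquad P=P_k,\qquad N=pqP,\qquad n=65N,\qquad e=n+1.$$
Here $P_0=1$. Note that $n$ is odd and $e$ is even.

For $r\in\{p,q\}$, set $F_r=\Phi/\langle\!\langle\mu^r\rangle\!\rangle$. Map $W$ to $F_r$ by
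$$u_j\longmapsto\sigma^{(\sigma\mu^j)^2}=(\sigma\mu^{-j}\sigma\mu^j\sigma)^{\mu^j}.$$
A nonempty product of the elements $\sigma\mu^{-j}\sigma\mu^j\sigma$, with distinct consecutive indices, has a normal form that begins and ends with $\sigma$. Hence $W$ embeds in $F_r$, and $\langle\mu,W\rangle=\langle\mu\rangle*W$. Every $u_j$ equals $\sigma$ modulo $\Psi$.

Let $G$ be the image of $\Phi$ in $F_p\times F_q$. It consists of the pairs of elements of equal parity, so that
$$G=\big((\mathbb Z/p*\mathbb Z/p)\times(\mathbb Z/q*\mathbb Z/q)\big)\rtimes\mathbb Z/2
=\langle\sigma,\mu\mid\sigma^2,\ \mu^{pq},\ [\mu^p,(\sigma\mu^q)^2]\rangle.\tag{2}$$
The same presentation holds with the generator $\mu^P$ in place of $\mu$.

Let $J$ be the normal closure of $(\sigma\mu^P)^2$ in $\Phi$. For $0\le s\le k$, set
$$\Phi_s=\langle\sigma,\mu^{P/P_s}\rangle,\qquad J_s=J\cap\Phi_s.$$
Then $J_0=\Psi\cap\Phi_0$. Its image in $G$ is the product of the images of $\Psi$ in $F_p$ and $F_q$.

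We can thus choose $f_2,\dots,f_k\in J_0$ such that the images of the $\sigma^{f_s}$ in $G$ are the pairs
$$(u_i,u_i)\quad\text{and}\quad(u_i^\rho,u_i),\qquad 1\le i\le l,\quad \rho\in\mathcal R.$$
Set $f_1=f_2$. For each input $\omega$, compute an element $w\in J_0$ whose image is $([\omega,u_l],1)$. Let $M_0\le G$ be generated by $\mu$ and the $\sigma^{f_s}$.

**Lemma 3.1.** *If $\omega$ is trivial, then $w$ equals, in $G$, a product of an even number of the elements $\sigma^{f_2},\dots,\sigma^{f_k}$. Otherwise, $w\notin M_0$.*

**Proof:** This is Mihailova's argument. The listed pairs generate a subgroup of $W\times W$ that contains the diagonal and the elements $([u_i,\rho],1)$. It therefore contains $[R,W]\times1$. Since $w$ is even, the first assertion follows.

The group $M_0$ lies in $(\langle\mu\rangle*W)\times(\langle\mu\rangle*W)$. The natural map to $W/R\times W/R$ sends $M_0$ into the diagonal. When $\omega$ is nontrivial, it sends $w$ outside the diagonal. ⋄

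Set $\gamma_s=\mu^{N/p_s}\in\Phi_s$, and define $w_s\in J_s$ by
$$w_1=[w^{\gamma_1},w]=[[w,\gamma_1],w],\qquad w_s=[w_{s-1},\gamma_s]\quad(2\le s\le k).$$

### 3.2 The blocks and the surgeries

Take the connected sum of the following blocks, in the indicated order. Each block except the first comes with one relation.

1. A block with group $T_3$. Its meridian is $\zeta$, and $t_0$ is the element of order two in $A_3$.
2. A block with group $\langle a\rangle\cong\mathbb Z$, with the relation $a^\zeta=a^2$. Set $t=t_0^a$.
3. A block with group $\langle d\rangle\cong\mathbb Z$, with the relation $d^t=d^2$.
4. A block with group $\langle b\rangle\cong\mathbb Z$, with the relation $t^z=tb$. The word $z$ is defined below.
5. Three blocks with groups $T_5$, $T_{13}$ and $T_0$, whose meridians are set equal to $b^p$, $b^q$ and $b^{pq}$.
6. For $1\le j\le4k$, a metacyclic block with generator $g_j$ of odd order, whose meridian is set equal to a word $m_{j-1}$ defined below.

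We write $A,\delta,\ell,\alpha,Q$ for the objects of Subsection 2.1 in $T_5$, and $A',\delta',\ell',\alpha',Q'$ for those in $T_{13}$. The element $\ell$ of $T_0$ is denoted by $\lambda$. Set $\beta=\delta\alpha'\delta^{-1}\alpha$.

The letters $g_j$ come in $k$ groups of four, named $x_s,v_s,y_s,c_s$. Set $m_0=b^e$. The following table gives the orders of the letters, the words $m_j$, and auxiliary words $h_j$.

| $j$ | $g_j$ | order | $m_j$ | $h_j$ |
|---|---|---|---|---|
| $4s-3$ | $x_s$ | $3$ | $m_{j-1}^e$ | $\beta$ |
| $4s-2$ | $v_s$ | $pq$ | $m_{j-1}^e\,v_s$ | $\beta$ |
| $4s-1$ | $y_s$ | $P_{s-1}$ | $m_{j-1}^e\,y_s$ | $\beta\,x_sX_s$ |
| $4s$ | $c_s$ | $p_s$ | $m_{j-1}^e\,c_s$ | $\delta\delta'x_s$ |

Here $X_s=\varphi[t^{x_s},v_s](f_s)$ is computed in the abstract group $(\langle x_s\rangle*\langle v_s\rangle)\rtimes\langle t\rangle$, where $t$ inverts $x_s$ and $v_s$. Since $f_s$ is even, we may and do write $X_s$ as a word in $x_s$ and $v_s$.

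Finally, set
$$C_j=b^{\,ne^j/2},\qquad z_j=(C_jh_j)\,g_j\,(C_jh_j)^{-1},\qquad z=z_{4k}\cdots z_2z_1\,\delta\delta'\lambda.$$

Let $Y$ be the result of surgery on circles that represent the relations in items 2 to 6, and set $\pi=\pi_1(Y)$. The manifold $Y$ does not depend on $\omega$.

**Lemma 3.2.** *Surgery on a circle of $Y$ that represents $\zeta$ gives the standard $S^4$, for both framings.*

**Proof:** Isotope the circle to the core of the first block. Modulo the group of that block, $\zeta=t=1$, and the relations in items 2, 3 and 4 become $a=1$, $d=1$ and $b=1$. Each remaining relation equates a meridian with a word in the earlier blocks. So Proposition 2.3 applies. ⋄

Set $\tau=t\ell\ell'$. We shall see that $\tau^2=1$ in $\pi$. We can then define
$$\psi_s=\varphi[\tau,m_{4s}],\qquad\theta_\omega=\psi_k(w_k).$$
The *test element* $\theta_\omega$ is given by a word that is computable from $\omega$.

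### 3.3 The key proposition

In $\pi$, we have $t^2=1$, and $tb$ is conjugate to $t$. Hence $t$ inverts $b$.

In this subsection, we work in any group where $t^2=(tb)^2=1$ and where the relations of items 5 and 6 hold. Let $K_j$ be the subgroup generated by the $\langle t,b\rangle$-conjugates of $A,A',g_1,\dots,g_j$. Then $m_j\in\langle b\rangle K_j$ and $h_j\in K_{j-1}$.

**Lemma 3.3.**

1. *We have $m_j^N=b^{Ne^{j+1}}$, and this element commutes with $g_1,\dots,g_j$.*
2. *The element $E_j=m_j^n=b^{ne^{j+1}}$ centralizes $K_j$. For $j<4k$, it inverts $g_{j+1}$.*
3. *The element $m_{4s}^{pqP_s}$ is a power of $b^{pq}$.*

**Proof:** The meridian $m_{j-1}$ inverts $g_j$, so $m_{j-1}^e$ commutes with $g_j$. The orders of $v_s,y_s,c_s$ divide $N$. Hence $m_j^N=m_{j-1}^{eN}$, and this element commutes with $g_j$. The first assertion follows by induction. The third follows in the same way, because these orders divide $pqP_s$.

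For the second, $b^{5p}$ centralizes $A$ and $b^{13q}$ centralizes $A'$. Moreover, $\langle t,b\rangle$ normalizes $\langle E_j\rangle$, and $n$ is odd. ⋄

**Proposition 3.4.** *The relation $t^z=tb$ implies the following.*

$(*)$ *The element $t$ acts on $A$ as $\iota$, the element $t\ell$ acts on $A'$ as $\iota$, and $t^{h_j}$ inverts $g_j$ for every $j$.*

*Conversely, $(*)$ implies $t^{\delta\delta'}=\tau$ and $t^z=\tau^\lambda$.*

**Proof:** Set $\tau_j=t^{C_jh_j}$. Since $t^{C_j}=tE_{j-1}$, we have $\tau_j=t^{h_j}E_{j-1}$. So the following three conditions are equivalent: $t^{h_j}$ inverts $g_j$; $\tau_j$ commutes with $g_j$; and $t^{z_j}=t$. The converse assertion follows at once.

Now assume that $t^{z_j\cdots z_1\delta\delta'\lambda}=tb$, as is the case for $j=4k$. The element $E_{j-1}$ commutes with $C_j$, $h_j$, $z_{j-1},\dots,z_1$, $\delta$, $\delta'$ and $\lambda$. It is inverted by $t$ and by $tb$. Therefore it is inverted by both $\tau_j$ and $\tau_j^{g_j}$. By Lemma 2.2(1), $\tau_j$ commutes with $g_j$, and $z_j$ can be erased from the equation.

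Descending induction gives the assertions about all the $g_j$, and it leaves us with $t^{\delta\delta'\lambda}=tb$. Thus $t^{\delta\delta'}$ inverts $b^{pq}$.

Choose $i$ with $5pi\equiv1\pmod{13}$. The element $b^{5pqi}$ commutes with $\delta$, so it is inverted by $t^\delta$ as well as by $t^{\delta\delta'}$. By Lemma 2.2(2), $t^\delta$ acts on $A'$ as $\iota$, and $t^{\delta\delta'}=t^\delta\ell'$.

Since $\ell'$ commutes with $b^q$, it follows that $t^\delta$ inverts $b^{pq}$. Apply Lemma 2.2(2) again, to $b^{pqi'}$ with $qi'\equiv1\pmod 5$. It shows that $t$ acts on $A$ as $\iota$ and that $t^\delta=t\ell$. ⋄

Under $(*)$, we have $\tau^2=1$, and $\tau$ inverts $b^{pq}$.

## 4 The test element of a trivial input

In this section, we work in $\pi$.

### 4.1 One group of four letters

Fix $s\in\{1,\dots,k\}$, and drop the index $s$ from $x,v,y,c,X$. Set
$$m=m_{4s-4},\qquad m'=m^{e^2},\qquad\widetilde m=m_{4s-1}.$$
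Then $m'$ commutes with $x$ and $v$, and
$$m_{4s-2}=m'v,\qquad\widetilde m=(m'^e v)\,y,\qquad m_{4s}=\widetilde m^{\,e}c.$$
The element $y$ commutes with $m'^ev=(m'v)^e$.

Let $H=\langle m,t,A,A'\rangle$, and let $L$ be the normal closure in $H$ of $A$, $A'$ and $(tm)^2$. The group $L$ contains $\psi_{s-1}(\Psi)$. It is contained in $K_{4s-4}$, so $m^n$ centralizes it.

**Lemma 4.1.** *The element $t$ inverts $m^{P_{s-1}}$. The elements $x,v,y$ centralize $L$. Furthermore, $t$ inverts $x$ and $v$, and $t^{xX}$ inverts $y$.*

**Proof:** We use induction on $s$. The first assertion is clear for $s=1$. If the whole lemma holds for $s$, then
$$m_{4s}^{P_s}=m^{e^4P_s}v^{eP_s}$$
is a product of two commuting elements inverted by $t$. This gives the first assertion for $s+1$. It remains to deduce the other assertions from the first one.

We treat $g=x,v,y$ in this order. By Proposition 3.4, $g$ is inverted by $m_*=m^{e^i}u$ and by $t^{\beta Z}$, where $(i,u,Z)$ is respectively
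$$(0,1,1),\qquad(1,1,1),\qquad(2,v,xX).$$
In each case, $u$ and $Z$ commute with $m^{e^i}$, and they are already known to centralize $L$. Let $C$ be the centralizer of $g$. It is normalized by $\langle m_*,t^{\beta Z}\rangle$, and it contains the square of every element of this group.

We first show that $C$ contains $A$ and $A'$. By $(*)$,
$$t^{\beta Z}=t^Z\Pi,\qquad\text{where }\Pi=Q\,Q'^{\,\delta^{-1}\alpha}.$$
Let $B$ be a power of $m_*^N$. By Lemma 3.3, it is a power of $b$ that commutes with $Z$. Since $t^Z\Pi=\Pi^{-1}t^Z$, we get
$$[\Pi,B]=(t^Z\Pi B)^2\in C.$$
Now $Ne$ is prime to $65$. So we may choose $B$ to act on $A$ and on $A'$ as any two prescribed powers of their meridians.

Let $B$ act trivially on $A$. Then $[\Pi,B]=[Q',B]^{\delta^{-1}\alpha}$, and Lemma 2.1 gives $A'^{\,\delta^{-1}\alpha}\subset C$. As $B$ normalizes $C$, it follows that $[Q,B]\in C$ for every $B$. Hence $A\subset C$ by Lemma 2.1, and then $A'\subset C$. In particular, $\Pi\in C$, so $t^Z$ inverts $g$.

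The elements $m_*$ and $t^Z$ normalize $C$, and they act on $L$ as $m$ and $t$ do. Therefore $L\cap C$ is normal in $H$. It contains
$$(t^Zm_*^{pq})^2=\big((tm^{e^ipq})^2\big)^Z=(tm^{pq})^2,$$
where the last equality uses (1). So in $H/(L\cap C)$, the element $t$ inverts $m^{pq}$. It also inverts $m^{P_{s-1}}$, and the two exponents are coprime. Thus $(tm)^2\in L\cap C$, and $L\subset C$. ⋄

Let $N_s\subset\Psi$ be the normal closure in $\Phi$ of $(\sigma^{f_s}\gamma_1)^2$.

**Lemma 4.2.** *We have $\varphi[\tau,\widetilde m]=\psi_{s-1}$ on $J$, and $\varphi[\tau^x,\widetilde m]=\psi_{s-1}$ on $N_s$.*

**Proof:** Set $V=\langle x,v,y\rangle$ and $H'=\langle m',t,L\rangle$. The elements $m'$ and $t$ normalize $\langle x,v\rangle$, while $m'v$ and $t^{xX}$ invert $y$. Hence $H'$ normalizes $V$. By Lemma 4.1, $L$ acts trivially on $V$.

View $\tau$, $\tau^x$ and $\widetilde m=m'^e\cdot vy$ in the abstract semidirect product $V\rtimes H'$, which maps to $\pi$. For both homomorphisms of the statement, the projection to $H'$ is $\varphi[\tau,m^{e^3}]$. By (1), this projection agrees with $\psi_{s-1}$ on $\Psi$.

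It remains to show that the $V$-components vanish. We check this in $V\rtimes(H'/L)$, where $\tau=t$ and $t$ inverts $m'$.

In this group, $t$ inverts $\widetilde m^{\,P}=(m'^ev)^P$. So $\varphi[t,\widetilde m]$ kills $J$.

Since $f_s\in\Psi\cap\Phi_0$, formula (1) gives
$$\varphi[t^x,\widetilde m](f_s)=\varphi[t^x,m'^ev](f_s)=\varphi[t^x,v](f_s)=X.$$
So $\varphi[t^x,\widetilde m]$ maps $\sigma^{f_s}$ to $t^{xX}$. It maps $\gamma_1$ to $m'^{\,eN/p_1}y^{N/p_1}$, a product of two commuting elements inverted by $t^{xX}$. Hence it kills $N_s$. ⋄

**Corollary 4.3.** *We have $\psi_s=\psi_{s-1}$ on $J_{s-1}$. For $g\in N_s\cap J_{s-1}$, we have $\psi_s([g,\gamma_s])=1$.*

**Proof:** The exponent $P/P_{s-1}$ is a multiple of the order of $c$. So $\psi_s=\varphi[\tau,\widetilde m^{\,e}]$ on $\Phi_{s-1}$. The first assertion now follows from (1) and Lemma 4.2.

For $g\in N_s\cap J_{s-1}$, we get
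$$\psi_s(g)=\psi_{s-1}(g)=\varphi[\tau^x,\widetilde m](g).$$
Both $\tau^x=t^{h_{4s}}$ and $\widetilde m$ invert $c$, and $\Psi$ is generated by squares. Thus $\psi_s(g)$ commutes with $c$.

The element $\psi_s(\gamma_s)$ is a power of $c$ times a power of $m^{pqP_{s-1}}$. By Lemma 3.3(3), $\tau$ inverts $m^{pqP_{s-1}}$, so this element centralizes $\psi_{s-1}(\Psi)$. Hence $\psi_s(\gamma_s)$ commutes with $\psi_s(g)$. ⋄

### 4.2 Vanishing of the test element

**Proposition 4.4.** *If $\omega$ is trivial, then $\theta_\omega=1$ in $\pi$.*

**Proof:** Set $Z_s=J_s\cap\ker\psi_s$. This is a normal subgroup of $\Phi_s$, and $Z_{s-1}\subset Z_s$ by Corollary 4.3.

We first check that $Z_0$ contains the kernel of $J_0\to G$. Let $B$ be a power of $b^q$. It commutes with $\ell'$, and $t\ell$ inverts $\ell'$, so
$$(\tau B)^2=(t\ell B)^2=[\ell,B].$$
This element commutes with $b^p$. Consequently, $\psi_0$ kills $[\mu^{pP},(\sigma\mu^{qP})^2]$. It also kills $(\sigma\mu^N)^2$.

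Consider the quotient of $\Phi_0$ by these two relators. In it, $\langle\mu^N\rangle$ is normal, and the quotient by $\langle\mu^N\rangle$ is $G$, by (2). Moreover, $\langle\mu^N\rangle$ injects into $\Phi/\Psi$, so it meets the image of $J_0$ trivially. This proves our claim about $Z_0$.

We now prove, by induction on $s\ge1$, that
$$w_s\in Z_s\prod_{j>s}(N_j\cap J_s).\tag{3}$$
All the factors are normal in $\Phi_s$.

A product of an even number of the $\sigma^{f_j}$ belongs to $J_0$. By Lemma 3.1, $w$ equals such a product modulo $Z_0$, with indices $j\ge2$. Each $\sigma^{f_j}$ inverts $\gamma_1$ modulo $N_j\cap\Phi_1$. Hence
$$[w,\gamma_1]\in Z_1\prod_{j\ge2}(N_j\cap\Phi_1).$$
Taking the commutator with $w\in J_1$ gives (3) for $s=1$.

Assume (3) for $s-1$, and work modulo the right-hand side of (3) for $s$. Then $w_{s-1}$ is congruent to some $g\in N_s\cap J_{s-1}$. So $w_s$ is congruent to $[g,\gamma_s]$, which belongs to $Z_s$ by Corollary 4.3.

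For $s=k$, formula (3) says that $\psi_k(w_k)=1$. ⋄

## 5 The test element of a nontrivial input

### 5.1 A group in which it survives

Start with $G_0=G$ and its subgroup $M_0$. Let $G_s$ be obtained from $G_{s-1}$ by adjoining an element $\kappa_s$ of order $p_s$ along $M_{s-1}$, with the parity character. Declare $\kappa_s$ to be even, and set
$$M_s=\langle M_{s-1},\kappa_s\rangle,\qquad\mu_s=\mu\,\kappa_1\cdots\kappa_s.$$
The factors of $\mu_s$ commute, and $\mu_s^e=\mu_s$.

**Lemma 5.1.** *If $\omega$ is nontrivial, then $\varphi[\sigma,\mu_k](w_k)$ has infinite order in $G_k$.*

**Proof:** On $\Phi_0$, this homomorphism is the natural map to $G$. It sends $\gamma_s$ to a generator of $\langle\kappa_s\rangle$. By Lemma 3.1, $w\notin M_0$. So the image of $w_1=[w^{\gamma_1},w]$ is cyclically reduced of length 8 in the amalgam $G_1$, and it lies outside $M_1$. Inductively, for $s\ge2$, the image of $w_s$ is cyclically reduced of length 4 in $G_s$. ⋄

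Let $D=\langle t,b\mid t^2,(tb)^2\rangle$ be the infinite dihedral group.

**Proposition 5.2.** *For $0\le s\le k$, there is a group $\Gamma_s\supset D$, equipped with homomorphisms from $T_5$, $T_{13}$ and the first $4s$ metacyclic groups, with the following properties.*

1. *The meridians of these blocks are as prescribed in Subsection 3.2, and $(*)$ holds for $j\le4s$.*
2. *There is a retraction $\Gamma_s\to D$ that kills $A$, $A'$ and the $g_j$.*
3. *There is a homomorphism $\chi_s\colon\langle\tau,m_{4s}\rangle\to G_s$ with $\chi_s(\tau)=\sigma$ and $\chi_s(m_{4s})=\mu_s$.*

**Proof:** *The case $s=0$.* Amalgamate $D$ with $T_5\rtimes\langle\iota\rangle$ by identifying $(b^p,t)$ with $(\xi,\iota)$. The result retracts onto $D$. Since $\ell\ne1$, the subgroups $\langle b\rangle$ and $\langle b^p,t\ell\rangle$ both meet the edge group in $\langle b^p\rangle$. Hence
$$\langle b,t\ell\rangle=\langle b\rangle*_{\langle b^p\rangle}\langle b^p,t\ell\rangle.$$
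This group maps to $F_p$ by $b\mapsto\mu$ and $t\ell\mapsto\sigma$.

Do the same with $T_{13}$ and $q$. The fibre product $\Gamma_0$ of the two resulting groups over $D$ has the three properties.

*Construction of $\Gamma_s$ from $\Gamma_{s-1}$.* We use the notation of Subsection 4.1, and a bar denotes images in $D$. We adjoin four letters. Each time, we do so along a subgroup with two given generators, whose images in $D$ are $t$ and a nontrivial power of $b$. Such a subgroup has a character that sends both generators to $-1$, and that factors through its image in $D$. We always use this character.

Starting from $D$, adjoin successively

- $x$ along $\langle t,\bar m\rangle$,
- $v$ along $\langle t,\bar m^e\rangle$,
- $y$ along $M=\langle t^{xX},\bar m'v\rangle$.

Call the result $\Lambda$. Let $\Gamma$ be the fibre product of $\Gamma_{s-1}$ and $\Lambda$ over $D$, with projections $\mathrm{pr}_1$ and $\mathrm{pr}_2$. Both groups embed naturally in $\Gamma$, where the kernels of their retractions commute.

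Let $\Gamma_s$ be obtained from $\Gamma$ by adjoining $c$ along $\langle\tau^x,\widetilde m\rangle$. Properties 1 and 2 hold by construction.

*A homomorphism on a subgroup of $\Lambda$.* By (A2), $\langle x,v\rangle=\langle x\rangle*\langle v\rangle$. In the subgroup $\langle x,v\rangle\rtimes\langle t,\bar m'\rangle$ of $\Lambda$, the element $\bar m'$ generates a normal subgroup. The quotient is the amalgam of dihedral groups
$$\langle x,t\rangle*_{\langle t\rangle}\langle v,t\rangle.$$
Set $S=\langle t^x,\bar m'v\rangle$. Its image in this amalgam is $\langle t^x\rangle*\langle v\rangle$, which meets $\langle v,t\rangle$ in $\langle v\rangle$. In particular, $t\notin S$. We also get a homomorphism $S\to G$ with $t^x\mapsto\sigma$ and $\bar m'v\mapsto\mu$.

By (1), $X=\varphi[t^x,\bar m'v](f_s)$. Thus $M\subset S$, and the image of $M$ in $G$ is $\langle\sigma^{f_s},\mu\rangle\subset M_0$.

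Set $\nu=(\bar m'v)^e$ and $S'=\langle t^x,\nu\rangle$. Since $e$ is even, an element of $M\cap S'$ inverts $y$ exactly when its image in $G$ is odd. By (A2), the homomorphism $S'\to G$ extends to
$$\chi'\colon\langle S',y\rangle\to G_{s-1},\qquad\chi'(y)=\kappa_1\cdots\kappa_{s-1}.$$
We have $\mathrm{pr}_2(\widetilde m)=\nu y$ and $\mathrm{pr}_1(\widetilde m)=m^{e^3}$. Comparing on generators gives
$$\chi_{s-1}\circ\mathrm{pr}_1=\chi'\circ\mathrm{pr}_2\quad\text{on }\langle\tau^x,\widetilde m\rangle.\tag{4}$$

*Construction of $\chi_s$.* On $\langle\tau,\widetilde m^{\,e}\rangle$, the homomorphism $\chi_{s-1}\circ\mathrm{pr}_1$ sends $\tau$ to $\sigma$ and $\widetilde m^{\,e}$ to $\mu_{s-1}$. We want to extend it by $c\mapsto\kappa_s$. By (A2), it suffices to show that every
$$\gamma\in\langle\tau,\widetilde m^{\,e}\rangle\cap\langle\tau^x,\widetilde m\rangle$$
commutes with $c$, and that its image commutes with $\kappa_s$.

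The element $t$ inverts $\nu$, and $\nu$ commutes with $y$. So $\mathrm{pr}_2(\gamma)$ lies in both
$$\langle y,y^t\rangle\rtimes\langle\nu,t\rangle\qquad\text{and}\qquad\langle y^g:g\in S'\rangle\rtimes S'.$$
The description of the image of $S$ shows that $\langle\nu,t\rangle\cap S'=\langle\nu\rangle$. Since $M\subset S$ and $t\notin S$, the coset $Mt$ differs from all the cosets $Mg$ with $g\in S'$. By (A1), it follows that $\mathrm{pr}_2(\gamma)\in\langle y\rangle\times\langle\nu\rangle$.

By (4), the image of $\gamma$ in $G_{s-1}$ lies in $\langle\mu,\kappa_1,\dots,\kappa_{s-1}\rangle$, so it commutes with $\kappa_s$. The image of $\gamma$ in $D$ is a power of $b$. Because $\gamma\in\langle\tau,\widetilde m^{\,e}\rangle$, it is an even power of the image of $\widetilde m$. So $\gamma$ commutes with $c$.

The extension therefore exists, and it sends $m_{4s}=\widetilde m^{\,e}c$ to $\mu_s$. ⋄

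### 5.2 Proofs of the statements of the introduction

Write $\theta=\theta_\omega$, and set
$$U_\omega=d\,(\theta d\theta^{-1}d^{-1}\theta)\,d^{-1}.$$

**Proposition 5.3.** *If $\omega$ is nontrivial, then $\theta_\omega$ has infinite order in $\pi/\langle\!\langle\zeta U_\omega^{-1}\rangle\!\rangle$.*

**Proof:** By Lemma 5.1 and Proposition 5.2, $\theta$ has infinite order in $\Gamma_k$. We enlarge $\Gamma_k$ in three steps, until it contains images of all the blocks and all the relations hold.

First, the subgroups $\langle b^{pq},\tau\rangle$ and $\langle b^{pq},tb\rangle$ are infinite dihedral. Form the HNN extension whose stable letter $\lambda$ commutes with $b^{pq}$ and satisfies $\tau^\lambda=tb$. Amalgamate it with $T_0$ along $\langle b^{pq},\lambda\rangle\cong\mathbb Z^2$. By the converse part of Proposition 3.4, we now have $t^z=tb$.

Second, amalgamate along $\langle t\rangle$ with the group $\langle d,t\mid t^2=1,\ d^t=d^2\rangle$ of order 6. Every nonzero power of $U_\omega$ has a reduced form that begins with $d$ and ends with $d^{-1}$, and $d^{-1}td\notin\langle t\rangle$. Hence
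$$\langle U_\omega,t\rangle\cong\mathbb Z*\mathbb Z/2.$$

Third, consider $T_3*_{\langle\zeta\rangle}\langle\zeta,a\mid a^\zeta=a^2\rangle$. We have $t_0\notin\langle\zeta\rangle$, and $a\zeta^ia^{-1}\notin\langle\zeta\rangle$ for $i\neq0$. Hence
$$\langle\zeta,t_0^a\rangle\cong\mathbb Z*\mathbb Z/2.$$
Amalgamate this group with the previous one by $\zeta=U_\omega$ and $t_0^a=t$.

The resulting group contains $\Gamma_k$. It satisfies all the relations of $\pi$, together with $\zeta=U_\omega$. ⋄

**Proof of Theorem 1.1:** Let $X_\omega$ be obtained from $Y$ by surgery on a circle that represents $\zeta U_\omega^{-1}$, with either framing.

This construction is effective. Fix a triangulation of $Y$ and edge loops that represent the generators of $\pi$. From the word $\zeta U_\omega^{-1}$, compute an embedded circle in a subdivision, and a regular neighborhood of it. Find a PL homeomorphism of this neighborhood with $S^1\times D^3$ by exhaustive search, and replace the neighborhood by $D^2\times S^2$.

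If $\omega$ is trivial, then $\theta_\omega=1$ by Proposition 4.4, so $U_\omega=1$ in $\pi$. The circle then represents $\zeta$, and $X_\omega$ is the standard $S^4$ by Lemma 3.2. If $\omega$ is nontrivial, then $\pi_1(X_\omega)\neq1$ by Proposition 5.3. ⋄

**Proof of Corollary 1.2:** Let $X$ be a closed connected smooth 4-manifold. If $\omega$ is trivial, then $X\#X_\omega$ is diffeomorphic to $X$. Otherwise, its fundamental group has a larger rank than $\pi_1(X)$, by Grushko's theorem. This is the argument of [CL], and it proves the first assertion.

The suspension of $X_\omega$ is a combinatorial 5-manifold exactly when $X_\omega$ is a PL 4-sphere. This proves the second assertion.

Bistellar moves preserve the PL type. A computable bound would thus let us recognize $S^4$ by trying all sequences of moves up to that length. This proves the third assertion. ⋄

**Proof of Theorem 1.3:** By Lemma 3.2, surgery on $\zeta$ turns $Y$ into the standard $S^4$. The belt sphere of this surgery is a smooth 2-knot. Its complement is diffeomorphic to the complement of a circle in $Y$, so its group is $\pi$. By Propositions 4.4 and 5.3, $\theta_\omega=1$ in $\pi$ if and only if $\omega$ is trivial. ⋄

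## References

[BHP] W. W. Boone, W. Haken and V. Poénaru, *On recursively unsolvable problems in topology and their classification*, in Contributions to Mathematical Logic, North-Holland, 1968, 37–74.

[CL] A. V. Chernavsky and V. P. Leksine, *Unrecognizability of manifolds*, Ann. Pure Appl. Logic 141 (2006), 325–335.

[Gl] H. Gluck, *The embedding of two-spheres in the four-sphere*, Trans. Amer. Math. Soc. 104 (1962), 308–333.

[GGS] F. González-Acuña, C. McA. Gordon and J. Simon, *Unsolvable problems about higher-dimensional knots and related groups*, Enseign. Math. 56 (2010), 143–171.

[Go1] C. McA. Gordon, *Knots in the 4-sphere*, Comment. Math. Helv. 51 (1976), 585–596.

[Go2] C. McA. Gordon, *On the homeomorphism problem for 4-manifolds*, New Zealand J. Math. 52 (2021–2022).

[JP] J. Joseph and P. Pongtanapaisan, *Meridional rank and bridge number of knotted 2-spheres*, Canad. J. Math.

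[Ka] T. Kanenobu, *Weak unknotting number of a composite 2-knot*, J. Knot Theory Ramifications 5 (1996).

[KLR] M. Kegel, S. Y. Li and Q. Ren, *Small undecidable groups and unrecognizable 4-manifolds*, arXiv:2609.10461.

[LN] B. Lishak and A. Nabutovsky, *Sizes of spaces of triangulations of 4-manifolds and balanced presentations of the trivial group*, preprint, 2016.

[LS] R. C. Lyndon and P. E. Schupp, *Combinatorial group theory*, Springer, 1977.

[MV] J. P. Macmanus and V. Vankov, *Undecidability in two-relator presentations and four-manifolds*, arXiv:2612.23192.

[Ma] A. A. Markov, *The insolubility of the problem of homeomorphy*, Dokl. Akad. Nauk SSSR 121 (1958), 218–220.

[Mi] K. A. Mihailova, *The occurrence problem for direct products of groups*, Dokl. Akad. Nauk SSSR 119 (1958), 1103–1105.

[Ra] M. O. Rabin, *Recursive unsolvability of group theoretic problems*, Ann. of Math. 67 (1958), 172–194.

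[Ru] J. H. Rubinstein, *An algorithm to recognize the 3-sphere*, Proc. ICM Zürich 1994, Birkhäuser, 1995, 601–611.

[Ta] M. Tancer, *Simpler algorithmically unrecognizable 4-manifolds*, preprint, 2023.

[Th] A. Thompson, *Thin position and the recognition problem for $S^3$*, Math. Res. Lett. 1 (1994), 613–630.

[VKF] I. A. Volodin, V. E. Kuznetsov and A. T. Fomenko, *The problem of discriminating algorithmically the standard three-dimensional sphere*, Russian Math. Surveys 29:5 (1974), 71–172.

[Ze] E. C. Zeeman, *Twisting spun knots*, Trans. Amer. Math. Soc. 115 (1965), 471–495.
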